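\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Bad}{\mathbf{Bad}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\dd}{\,\mathrm d}

\begin{document}
\title[Fourier dimension of badly approximable matrices]{Diophantine approximation and Fourier dimension of sets: badly approximable systems of linear forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Bad(m,n)$ be the set of badly approximable real $m\times n$ matrices. We prove that its Fourier dimension is exactly $2mn/(m+n)$ whenever $|m-n|\ge12$, and also for vectors with at least nine coordinates. For these vectors, the upper bound of Hambrook-Yu (2023) is therefore the true value. We also construct, whenever $|m-n|\ge2$, Kaufman-type measures on compact subsets of $\Bad(m,n)$ whose Fourier dimension is within $1$ of $2mn/(m+n)$.
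\end{abstract}
\keywords{Badly approximable matrices, Fourier dimension, Space of lattices.}
\subjclass[2020]{Primary 11J83; Secondary 28A80, 37A17, 42B10}
\maketitle

\section{Introduction}
\subsection{Metric Diophantine approximation}
Let $x\in\R^{m\times n}$. We write vectors as rows, and denote by $\|\cdot\|$ the distance to $\Z^n$. By Dirichlet's theorem, $\|qx\|\ll|q|^{-m/n}$ for infinitely many $q\in\Z^m$. The matrices for which the exponent can be raised to $\tau>m/n$ form the well-approximable set
$$W_{m,n}(\tau):=\big\{x\colon\|qx\|<|q|^{-\tau}\text{ for infinitely many }q\in\Z^m\big\}.$$
At the other extreme is the badly approximable set
$$\Bad(m,n):=\Big\{x\colon\inf_{q\in\Z^m\setminus\{0\}}|q|^m\|qx\|^n>0\Big\}.$$
It is Lebesgue null, and Schmidt \cite{S69} showed that its Hausdorff dimension is $mn$. By Davenport-Schmidt \cite{DS70}, $\Bad(1,1)$ is the set of Dirichlet improvable irrationals.

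\subsection{Fourier dimension of Diophantine sets}
Following \cite{EPS15,HLW26,TZ26}, for a Borel set $A\subset\R^k$ we put
$$\dim_{\rm F}A:=\sup\big\{t\le k\colon|\widehat\mu(\xi)|\ll|\xi|^{-t/2}\text{ for some probability }\mu\text{ with }\mu(A)=1\big\}.$$
Requiring $\mu$ to be supported on a compact subset of $A$ gives the compact Fourier dimension $\dim_{\rm FC}A\le\dim_{\rm F}A$.

The well-approximable side is well understood. Kaufman \cite{K81} proved that $W_{1,1}(\tau)$ is a Salem set, that is, its Fourier and Hausdorff dimensions agree. Hambrook-Yu \cite{HY23} found the value $2m/(1+\tau)$ for $W_{m,n}(\tau)$. He-Li-Wang \cite{HLW26} recently obtained the same value for sets of exact approximation order.

Much less is known when rational approximations must be avoided at every scale. Kaufman \cite{K80} constructed measures with polynomial Fourier decay on $\Bad(1,1)$; see also \cite{QR03,JS16}. Tan-Zhou \cite{TZ24} adapted the construction to Dirichlet non-improvable numbers which are not well approximable. These arguments use continued fractions, and they do not give the exact dimension. In higher dimensions there is an upper bound.

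\begin{thm}[Hambrook-Yu, \cite{HY23}]
For every $k\ge1$, $\dim_{\rm FC}\Bad(1,k)\le\frac{2k}{k+1}$.
\end{thm}

We know of no published lower bound when $mn>1$. Our main result gives the exact value for all $(m,n)$ outside a band of bounded width around the diagonal.

\begin{thm}\label{main}
Suppose that $|m-n|\ge12$, or that $\min\{m,n\}=1$ and $\max\{m,n\}\ge9$. Then
$$\dim_{\rm F}\Bad(m,n)=\frac{2mn}{m+n}.$$
\end{thm}

This is the limit of $\dim_{\rm F}W_{m,n}(\tau)$ as $\tau$ decreases to $m/n$. The upper bound needs no restriction on $(m,n)$.

\begin{thm}\label{upper}
Let $\mu$ be a finite measure on $\R^{m\times n}$ with $|\widehat\mu(\xi)|\ll|\xi|^{-\sigma}$ for some $\sigma>\frac{mn}{m+n}$. Then $\mu(\Bad(m,n))=0$.
\end{thm}

On compact subsets we lose less than $1$, in a wider range.

\begin{thm}\label{compact}
If $|m-n|\ge2$, then
$$\dim_{\rm FC}\Bad(m,n)\ge\frac{2(mn-\min\{m,n\})}{m+n}>\frac{2mn}{m+n}-1.$$
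\end{thm}

Polynomial decay passes to images under nonzero linear forms, so the criterion of Davenport-Erd\H os-LeVeque \cite{DEL63} gives the following.

\begin{cor}
If $|m-n|\ge2$, there are badly approximable $m\times n$ matrices for which every nontrivial integer combination of the entries is absolutely normal.
\end{cor}

\begin{rem}
We do not determine $\dim_{\rm FC}\Bad(m,n)$ exactly, nor $\dim_{\rm F}\Bad(m,n)$ for the remaining pairs. In particular, it remains open whether $\Bad(1,1)$ is Salem (see \cite{TZ26}).
\end{rem}

We outline the proof. A Fourier coefficient of our measure is bounded by the average, along an expanded closed horosphere, of a local oscillation function on the space of lattices. This function is small in $L^2$ because the measure varies slowly under rotations. We compare the horosphere with Haar measure by counting lattice points. The resulting bound is sharp except near rank one frequencies in rational directions of small height. There, a spectral gap shows that the excess is dominated by a function of small mass with optimal Fourier decay. So it can be cancelled by adding an absolutely continuous measure, which is afterwards moved into $\Bad(m,n)$.

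\section{Preliminaries}
By Khintchine's transference principle, transposition maps $\Bad(m,n)$ onto $\Bad(n,m)$. We therefore assume $m\ge n$, write $\Bad=\Bad(m,n)$, and put
$$d=m+n,\qquad j=m-n,\qquad s=mn/d.$$
We work on $\T=\R^{m\times n}/\Z^{m\times n}$, with the pairing $\operatorname{tr}(\xi^\top x)$. A measure on $\T$ yields one on $\R^{m\times n}$ with the same polynomial decay, on multiplying its periodic extension by a smooth bump. The symbol $|\cdot|$ denotes the Euclidean norm of a vector and the operator norm of a matrix; $|\cdot|_2$ is the Hilbert-Schmidt norm.

\subsection{The space of lattices}
Let $G=\SL_d(\R)$, and let $X=\SL_d(\Z)\backslash G$ be the space of unimodular lattices, with its invariant probability measure. Put
$$u_y=\begin{pmatrix}I_m&y\\0&I_n\end{pmatrix},\qquad a_t=\begin{pmatrix}t^{-n/d}I_m&0\\0&t^{m/d}I_n\end{pmatrix},$$
and let $P\subset G$ be the group of lower block triangular matrices. Define
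$$\Lambda_t(x)=\Z^du_xa_t=\big\{(t^{-n/d}q,\ t^{m/d}(qx+k))\colon q\in\Z^m,\ k\in\Z^n\big\}.$$
Then $\Lambda_t(x+y/t)=\Lambda_t(x)u_y$. By Dani \cite{D85}, $x\in\Bad$ if and only if $\{\Lambda_t(x)\}_{t\ge1}$ is bounded.

\begin{lemma}[Kleinbock-Margulis, \cite{KM96}]\label{KM}
For $\beta\in C_c^\infty(X)$, we have $\int_{[0,1]^{m\times n}}\beta(\Lambda u_ya_t)\dd y\to\int_X\beta$ as $t\to\infty$, uniformly for $\Lambda$ in compact sets.
\end{lemma}

\subsection{Counting lattice points}
Let $\mathcal K$ be a symmetric convex body and $\Gamma$ a unimodular lattice. We use two standard bounds, with constants depending only on the dimension and on $C$:
\begin{align}
\sharp(\Gamma\cap C\mathcal K)&\ll\operatorname{vol}(\mathcal K)\,\sharp(\Gamma^*\cap\mathcal K^\circ),\label{dual}\\
\sharp(\Gamma\cap\mathcal K)&\ll\operatorname{vol}(\mathcal K\cap V)/\operatorname{covol}(\Gamma\cap V),\quad V=\operatorname{span}(\Gamma\cap\mathcal K).\label{blich}
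\end{align}
Here $\Gamma^*$ is the dual lattice and $\mathcal K^\circ$ the polar body. The first follows from John's theorem and Poisson summation with a band-limited majorant. The second is Blichfeldt's inequality.

For $w\in\R^d\setminus\{0\}$, let $X_w$ be the set of lattices containing $w$ as a primitive vector. It carries a probability measure invariant under the stabilizer of $w$.

\begin{lemma}[Siegel \cite{S45}, Rogers \cite{R55}, Thunder \cite{T98}]\label{mean}
Let $d\ge3$.

{\rm(1)} For Borel $\Psi\ge0$,
$$\int_X\sum_{w\in\Lambda\ \mathrm{primitive}}\Psi(\Lambda,w)\dd\Lambda=\frac1{\zeta(d)}\int_{\R^d}\int_{X_w}\Psi(\Lambda,w)\dd\Lambda\dd w.$$

{\rm(2)} The number of primitive vectors in a set of volume $v$ has second moment $O(v+v^2)$ on $X$.

{\rm(3)} For $1\le r<d$, the lattices having a sublattice of rank $r$ and covolume at most $t$ have measure $O(t^d)$.
\end{lemma}

\begin{lemma}\label{tail}
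Let $\mathcal E\subset\R^d$ be a centred ellipsoid of volume $v\ll1$, and let $\mathfrak n(\Lambda)=\sharp(\Lambda\cap\mathcal E)$. Let $X_{\rm II}$ be the set where $\Lambda\cap\mathcal E$ spans a space of dimension at least $2$. For $B\ge2$,
$$\int_{\{\mathfrak n\le B\}}\mathfrak n^d\ll\log B,\qquad\int_{X_{\rm II}\cap\{\mathfrak n\le B\}}\mathfrak n^d\ll v^2\log B.$$
\end{lemma}
\begin{proof}
By invariance we may take $\mathcal E$ to be a ball. Suppose that $\mathfrak n\ge t$ and that the span has dimension $r\ge1$. By (\ref{blich}), $\Lambda$ has a sublattice of rank $r$ and covolume $\ll v^{r/d}/t$. For $r<d$ this event has measure $\ll v^rt^{-d}$. For $r=d$ it forces $t\ll v$, so the same bound is trivial. Sum over dyadic $t$.
\end{proof}

\subsection{Spectral gap}
A unitary representation of $\SL_k(\R)$, $k\ge3$, without invariant vectors is strongly $L^p$ for all $p>2(k-1)$ \cite{H82,O02}. Hence $(\pi\otimes\bar\pi)^{\otimes l}$ is tempered when $2l\in\{k-1,k\}$ \cite{CHH88}, and the spectral transfer principle takes the following form.

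\begin{lemma}[Nevo, \cite{N98}]\label{nevo}
For such a representation $\pi$ and any probability measure $\vartheta$ on $\SL_k(\R)$, we have $\|\pi(\vartheta)\|\le\|\mathrm{reg}(\vartheta)\|^{1/k}$, where $\mathrm{reg}$ is the regular representation.
\end{lemma}

\subsection{Removing an absolutely continuous part}
The averaging over primes in the next proof goes back to Kaufman \cite{K81}.

\begin{lemma}\label{remove}
Let $\nu\neq0$ be a finite measure on $\T$ carried by $\Bad$, and let $\mathfrak c\ge0$ be integrable and lower semicontinuous. Suppose that $\lambda=\nu+\mathfrak c\dd x$ satisfies $|\widehat\lambda(\xi)|\ll|\xi|^{-\sigma}$, where $0<\sigma<s$. Then $\dim_{\rm F}\Bad\ge2\sigma$.
\end{lemma}
\begin{proof}
Normalize $\lambda(\T)=1$ and put $\alpha=\nu(\T)$. Fix $0<\sigma'<\sigma$, and write $[\mu]=\sup_\xi(1+|\xi|)^{\sigma'}|\widehat\mu(\xi)|$.

Let $l$ be a large prime. A vector not divisible by $l$ lies in a proportion at most $1/l$ of the sublattices of $\Z^m$ of index $l$. So at least half of these have no nonzero vector shorter than a small constant times $l^{1/m}$. By Minkowski's theorem, each such lattice is spanned by the columns of a matrix $A$ with $|A|\ll l^{1/m}$.

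Lift $\lambda$ uniformly under the covering $x\mapsto A^\top x$ of $\T$. The preimage of $\Bad$ lies in $\Bad$. The lift has Fourier coefficient $\widehat\lambda(A^{-1}\xi)$ if $A^{-1}\xi$ is integral, and $0$ otherwise. Average over these lattices, and then over the primes $l\in[K,2K]$. We obtain $\lambda_K=\nu_K+\mathfrak c_K\dd x$ of the same form as $\lambda$, with
$$|\widehat\lambda_K(\xi)|\ll K^{-1}\log(2|\xi|)\cdot(|\xi|K^{-1/m})^{-\sigma}\qquad(\xi\ne0).$$
Since $\sigma<m$, we have $[\lambda_K-\dd x]\to0$. Also $\nu_K\to\alpha\dd x$ weakly, since $\widehat\nu_K(\xi)=0$ for fixed $\xi\neq0$ and large $K$.

Start from $\mu_0=\lambda$, and suppose that $\mu_i=\nu^{(i)}+\mathfrak c^{(i)}\dd x$ is of this form. Choose a smooth $\varphi$ with $0\le\varphi\le\mathfrak c^{(i)}$ and $\int\varphi\ge\frac12\int\mathfrak c^{(i)}$, and put
$$\nu^{(i+1)}=\nu^{(i)}+\varphi\nu_K,\qquad\mathfrak c^{(i+1)}=\mathfrak c^{(i)}-\varphi+\varphi\mathfrak c_K.$$
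For large $K$ we have $[\mu_{i+1}-\mu_i]\le2^{-i}$ and $\int\mathfrak c^{(i+1)}\le(1-\alpha/4)\int\mathfrak c^{(i)}$. So $\nu^{(i)}$ increases to a nonzero finite measure $\mu$, carried by $\Bad$, with $[\mu]<\infty$.
\end{proof}

\section{Establishing Theorem \ref{upper}}
We start from a Fourier expansion as in \cite{HY23}. Project $\mu$ to $\T$, and assume, as we may, that $s<\sigma<n$. For $\varphi\in C_c^\infty(\R^d)$ put $\widetilde\varphi(\Lambda)=\sum_{0\ne v\in\Lambda}\varphi(v)$. For large $t$, Poisson summation gives
$$\widetilde\varphi(\Lambda_t(x))=t^{-s}\sum_{q\ne0}\sum_{k\in\Z^n}\varphi^\flat(t^{-n/d}q,t^{-m/d}k)\,e^{2\pi i\,qxk^\top},$$
where $\varphi^\flat$ is the Fourier transform in the last $n$ variables. Let $\psi\ge0$ be smooth on $\T$, so that $\psi\mu$ has the same decay as $\mu$. On integrating against $\psi\mu$, the terms with $k\ne0$ give
$O(t^{-s}t^{n(m-\sigma)/d}t^{m(n-\sigma)/d})=O(t^{s-\sigma})$. Hence
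\begin{equation}\label{sieg}
\int\widetilde\varphi(\Lambda_t(x))\psi\dd\mu\longrightarrow\int_{\R^d}\varphi\cdot\int\psi\dd\mu.
\end{equation}

For $0<c<1$, let $A_c$ be the closed set of $x$ for which no $\Lambda_t(x)$, $t\ge1$, has a nonzero vector in the open ball $B_c$. Take $0\le\varphi\le1$ supported in $B_c$, with $\int\varphi>0$. For $0<r<1$ take $\varphi_r\ge1_{B_r}$ with $\int\varphi_r\ll r^d$. The last successive minimum of a unimodular lattice is $\gg1$, so $\sharp(\Lambda\cap B_1)\ll r^{1-d}\,\sharp(\Lambda\cap B_r)$. Therefore
$$\widetilde\varphi(\Lambda_t(x))\ll r^{1-d}\big(1_{\T\setminus A_c}(x)+\widetilde\varphi_r(\Lambda_t(x))\big).$$
Apply (\ref{sieg}) to both sides, with $r$ small in terms of $\int\varphi$. We get $\int_{\T\setminus A_c}\psi\dd\mu\ge\delta\int\psi\dd\mu$, with $\delta>0$ independent of $\psi$. Letting $\psi\to1_{A_c}$ gives $\mu(A_c)=0$. Since $\Bad=\bigcup_kA_{1/k}$, the theorem follows. \qed

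\section{Establishing Theorem \ref{compact}}
From now on $j\ge2$, $\varepsilon>0$ is small, $N$ is large, and $\Theta=N^\varepsilon$. We write $A\la B$ if $A\ll_\varepsilon\Theta^CB$ with $C$ depending only on $m,n$. A quantity is \emph{negligible} if it is $O_{\varepsilon,k}(N^{-k})$ for every $k$.

\subsection{A Kaufman-type measure}\label{measure}
As in \cite{KM96}, we use equidistribution to keep orbits in a compact set. Choose $\beta\in C_c^\infty(X)$ with $0\le\beta\le1$, $\int\beta>1/2$, and $\beta(\Lambda_1(x))=1$ for all $x$. By Lemma \ref{KM} we can fix $L\ge2^{d/\varepsilon}$ such that
$$\bar\beta(\Lambda):=\int_{[0,1]^{m\times n}}\beta(\Lambda u_ya_L)\dd y\ge\tfrac12\quad\text{on }\operatorname{supp}\beta.$$
Let $x_0$ be uniform in $\T$. Given $x_i$, put $x_{i+1}=x_i+L^{-i}y_i$, where $y_i\in[0,1]^{m\times n}$ has density $\beta(\Lambda_{L^i}(x_i)u_ya_L)/\bar\beta(\Lambda_{L^i}(x_i))$. Let $\nu$ be the law of $x=\lim x_i$. Each $\Lambda_{L^i}(x)$ is a bounded translate of a point of $\operatorname{supp}\beta$. Thus $\nu$ is supported on a compact subset of $\Bad$.

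Let $\ell$ be least with $L^\ell\ge N^d$, so that $2^\ell\ll\Theta$. The density of $x_\ell$ is $2^\ell f_N$, where $f_N$ is the average over $y_0,\dots,y_{\ell-1}$ of
\begin{equation}\label{prod}
f(x)=\prod_{i=0}^\ell\beta_i(\Lambda_{L^i}(x)).
\end{equation}
Here $\beta_\ell=\beta$, and for $i<\ell$ we put $\beta_i(\Lambda)=\frac12(\beta/\bar\beta)(\Lambda u_{-z_i})$ with $z_i=\sum_{i\le k<\ell}L^{i-k}y_k$. These functions take values in $[0,1]$, and have a common compact support and uniformly bounded derivatives of each order. Moreover
\begin{equation}\label{approx}
\widehat\nu(\xi)=2^\ell\widehat{f_N}(\xi)+O(|\xi|N^{-d}).
\end{equation}
In what follows, $f$ is any one of the products (\ref{prod}).

\subsection{Local oscillation}
Let $S$ be a symmetric $m\times m$ matrix with eigenvalues $N\gg r_1\ge\dots\ge r_m\ge1$. Put $\hat S=\operatorname{diag}(S,I_n)$, and define, for $v\in\R^d$ and $Z\in\R^{d\times d}$,
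$$|v|_S=|v\hat S^{-1}|,\qquad\nn Z=\max\{|Z|,|\hat SZ\hat S^{-1}|\},\qquad\delta_S=\prod_{i<k\le m}\frac{r_k}{r_i}.$$
The norm $\nn\cdot$ is submultiplicative, and bounds the action of $Z$ for both $|\cdot|$ and $|\cdot|_S$. In an eigenbasis, its unit ball is comparable to the box $|Z_{ik}|\le\min\{1,r_k/r_i\}$, where $r_i=1$ for $i>m$. Put
$$B_S(K)=\{g\in G\colon\nn{g^{\pm1}}\le K\},\qquad\Omega_S(C)=\{\zeta\colon C^{-1}S^2\le I+\zeta\zeta^\top\le CS^2\}.$$

Fix a large constant $C_0=C_0(m,n)$. For $\zeta=S\zeta'$, the last condition reads $C^{-1}I\le S^{-2}+\zeta'\zeta'^\top\le CI$. So there is an even function $\psi_S(y)=(\det S)^n\psi(Sy)$, with $\psi$ in a fixed bounded set of Schwartz functions, such that $\widehat\psi_S=1$ on $\Omega_S(2C_0)$ and $\widehat\psi_S=0$ off $\Omega_S(3C_0)$.

Given a scale $\Theta\le M\le N$, write $f(x)=f_{\rm low}(x)\,b(\Lambda_M(x))$, where
$$b(\Lambda)=\prod_{L^i>M/\Theta}\beta_i(\Lambda a_{L^i/M}).$$
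To the pair $(M,S)$ we attach the functions
$$D(\Lambda)=\int_{|Sy|\le\Theta}b(\Lambda u_y)\psi_S(y)\dd y,\qquad F_k(\Lambda)=\sup_{g\in B_S(\Theta^k)}|D(\Lambda g)|,\qquad F=F_2.$$
The integral $D^\infty$ over all $y$ differs negligibly from $D$.

\begin{lemma}\label{osc}
For $k\le4$ we have:

{\rm(1)} $F_k\ll1$ and $\int_XF_k^2\la\delta_S$.

{\rm(2)} If $F_k(\Lambda)\ne0$, then $|w|^m|w|_S^n\ga1$, and so $|w|\ga1$, for all $0\neq w\in\Lambda$.
\end{lemma}
\begin{proof}
(1) The first bound holds because $\int|\psi_S|\ll1$. The set $B_S(\Theta^k)$ is covered by $\la1$ left translates of $\{e^Z\colon\operatorname{tr}Z=0,\ \nn Z\le1\}$. Apply Sobolev's inequality on this unit ball, and use the invariance of the measure on $X$. The constants are uniform in $S$, since $\nn\cdot$ is an algebra norm. It then suffices to show that $\|Z_1\cdots Z_lD^\infty\|_2^2\la\delta_S$ for $l\le d^2$ and $\nn{Z_i}\le1$.

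For $Z=\left(\begin{smallmatrix}A&V\\C&B\end{smallmatrix}\right)$ and $v(y)=V+Ay-yB-yCy$, we have
$$u_{-y}Zu_y=\begin{pmatrix}A-yC&0\\C&B+Cy\end{pmatrix}+\begin{pmatrix}0&v(y)\\0&0\end{pmatrix}.$$
If $\nn Z\le1$, the first matrix and $Sv(y)$ are polynomials in $Sy$ with bounded coefficients. We integrate the second term by parts. Neither differentiation nor multiplication by polynomials enlarges Fourier support. So $Z_1\cdots Z_lD^\infty$ is a sum of $O(1)$ functions $\int b'(\Lambda u_y)\psi'(y)\dd y$, where $b'$ is a derivative of $b$ along $P$, $\int|\psi'|\ll1$, and $\widehat{\psi'}$ is supported in $\Omega=\Omega_S(3C_0)$. Such a function has $L^2$ norm $\ll\|\Pi_\Omega b'\|_2$, where $\Pi_\Omega$ is the spectral projection for the action of $\{u_y\}$ on $L^2(X)$.

The map $Z\mapsto a_t^{-1}Za_t$ has norm $\ll\max\{1,1/t\}$ on the Lie algebra of $P$. So the derivatives of $b$ along $P$ of order $O(1)$ are $\la1$. Sobolev's inequality on $\mathrm{SO}(m)\subset P$ now gives
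$$\|\Pi_\Omega b'\|_2^2\ll\sum_{b''}\int_{\mathrm{SO}(m)}\|\Pi_{o\Omega}b''\|_2^2\dd o\la\sup_\zeta\operatorname{meas}\{o\colon o\zeta\in\Omega\},$$
where $b''$ runs over $O(1)$ such derivatives. If $\zeta$ and $o\zeta$ both lie in $\Omega$, then $|So^{\pm1}S^{-1}|\ll1$. These rotations are covered by $O(1)$ translates of the exponential of the set of antisymmetric matrices with $\nn Z\le1$. Hence they have measure $\ll\delta_S$.

(2) We have $b(\Lambda g)\ne0$ for some $g\in B_S(\Theta^{k+2})$. So $\Lambda ga_t$ lies in a fixed compact set for $1\le t\le r_1$. With $t=|w|/|w|_S$ we get $1\ll|wga_t|\la|w|^{m/d}|w|_S^{n/d}$.
\end{proof}

Call $\chi\colon\T\to[0,1]$ \emph{slow} for $(M,S)$ if, for each $k\ge1$, the derivatives of order $k$ of $y\mapsto\chi(x+S^{-1}y/M)$ are $O_k(\Theta^{-k/2})$. The function $f_{\rm low}$ is slow, as it has $O(\log N)$ factors.

\begin{lemma}\label{slow}
If $\chi$ is slow, then $\chi f-\chi f_{\rm low}\cdot D\circ\Lambda_M$ is the sum of a uniformly negligible function and a function whose Fourier coefficients vanish on $M\Omega_S(C_0)$.
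\end{lemma}
\begin{proof}
The function $(b-D^\infty)\circ\Lambda_M$ has no frequencies in $M\Omega_S(2C_0)$. By Taylor's formula, $\chi f_{\rm low}$ changes negligibly when its frequencies are smoothly cut off to $\{MS\zeta'\colon|\zeta'|\le c\}$. Take $c$ to be a small constant and multiply.
\end{proof}

\subsection{From the horosphere to Haar measure}
We use Margulis's thickening, with a box adapted to $S$. Let $\omega$ be a unit eigenvector of $S$ for $r_1$. Put
$$\mathcal P=\{p\in P\colon\nn{p-I}\le\Theta^{-2}\},\qquad\mathcal E=\{v\colon|v|_S\le M^{-n/d}\},\qquad\mathfrak n(\Lambda)=\sharp(\Lambda\cap\mathcal E).$$
Note that $\operatorname{vol}\mathcal E\asymp M^{-n}\det S$. Let $\rho(\Lambda)$ be the number of $m\times d$ matrices $W$ with rows in $\Lambda\cap\mathcal E$ and $|\omega W|\le M^{-n/d}$.

\begin{lemma}\label{transfer}
Suppose that $0\le\Phi(x)\le\Psi(\Lambda_M(x)p)$ for all $x\in\T$ and $p\in\mathcal P$, where $\Psi\ge0$. Then $\int_\T\Phi\la\int_X\Psi\rho$. Moreover, where $F\ne0$ we have $\rho\la\mathfrak n^{m-1}$ and $\mathfrak n\le N^{O(1)}$.
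\end{lemma}
\begin{proof}
In the coordinates $g=u_xa_Mp$, Haar measure is a constant multiple of $M^{mn}\dd x\dd p$, where $\dd p$ is right Haar measure. Also $\mathcal P$ has measure $\ga\delta_S$. Thus
$$\int\Phi\la\delta_S^{-1}M^{-mn}\int_X\Psi\,\mathcal N,$$
where $\mathcal N(\Lambda)$ counts the pairs $(x,p)\in\T\times\mathcal P$ with $\Lambda_M(x)p=\Lambda$.

The first $m$ columns of $g^{-1}$ lie in $\Lambda^*$ and form the matrix $M^{n/d}p^{-1}\binom I0$. It belongs to $2M^{n/d}\mathcal K$, where
$$\mathcal K=\{U\in\R^{d\times m}\colon|U|\le1,\ |\hat SUS^{-1}|\le1\},\qquad\operatorname{vol}\mathcal K\asymp\delta_S.$$
These columns determine the pair. Indeed, if $g'$ has the same columns, then $g'=\left(\begin{smallmatrix}I&*\\0&\gamma\end{smallmatrix}\right)g$ with an integral first factor. Comparing lower right blocks shows that $\gamma$ is close to $I$. So $\gamma=I$, and then $p'=p$ and $x'=x$ in $\T$.

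Every element of $\mathcal K^\circ$ has the form $W=W_1+S^{-1}W_2\hat S$ with $W_1,W_2$ bounded. So its rows have $|\cdot|_S\ll1$, and $|\omega W|\ll1$. Apply (\ref{dual}) to $(\Lambda^*)^m$ and a large constant multiple of $M^{n/d}\mathcal K$. This gives $\mathcal N\ll M^{mn}\delta_S\rho$, as required.

Finally, choose $i$ with $|\omega_i|\ge m^{-1/2}$. Given the other rows, row $i$ of a matrix counted by $\rho$ lies in a ball of radius $O(1)$. The last two claims now follow from Lemma \ref{osc}(2).
\end{proof}

\subsection{Conclusion}\label{crude}
Let $|\xi|\asymp N$. Put $S=(I+\xi\xi^\top/M^2)^{1/2}$, and choose $M$ by continuity so that $\det S=M^n$. Then $\xi\in M\Omega_S(1)$, $r_1\asymp N/M$, $r_i=1$ for $i>n$, and
\begin{equation}\label{Mxi}
M^{n+1}\asymp Nr_2\cdots r_n.
\end{equation}
Let $\chi$ be slow for $(M,S)$. As $d/(n+1)\ge2$, H\"older's inequality and Lemmas \ref{tail} and \ref{osc}--\ref{transfer} give, up to negligible terms,
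\begin{equation}\label{holder}
|\widehat{\chi f}(\xi)|\la\int_XF\mathfrak n^{m-1}\le\|F\|_{d/(n+1)}\Big(\int_{F\ne0}\mathfrak n^d\Big)^{(m-1)/d}\la\delta_S^{(n+1)/d}.
\end{equation}
With $\gamma=(m-1)/(n+1)$, we find from (\ref{Mxi}) that
\begin{equation}\label{delta}
\delta_S^{-1}=\prod_{i=1}^nr_i^{m+1-2i}\asymp N^{n\gamma}\prod_{i=2}^nr_i^{m+1-2i-\gamma}.
\end{equation}
For $2\le t\le n$, the exponents of $r_2,\dots,r_t$ add up to $(t-1)(m-t-1-\gamma)$. This is nonnegative, because $m-n-1-\gamma=(j-2)n/(n+1)$. Since the $r_i\ge1$ decrease, the last product is at least $1$. Taking $\chi=1$ and using (\ref{approx}), we obtain $|\widehat\nu(\xi)|\la N^{-n(m-1)/d}$. As $\varepsilon$ is arbitrary, Theorem \ref{compact} follows. \qed

\section{Proof of Theorem \ref{main}}
By Theorem \ref{upper}, only the lower bound remains. Fix a small $\eta>0$, and let $\varepsilon$ be small in terms of $\eta,m,n$.

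\subsection{Choice of parameters}
Put $h=\frac1{m-1}$ if $n=1$, and $h=\frac{n+2}{m-4}$ if $n\ge2$. From now on,
$$Q=N^{n/d},\quad M_0=N^{1/(n+1)},\quad M=M_0^{1+h},\quad R=\frac NM,\quad\kappa=\frac{n(m-1)}{2(d-1)}\ge\frac n4.$$
Note that $Q^m=N^s$. For $1\le H\le Q$ put $E=E(H)=(Q/H)^{2/(j-2)}$.

\begin{lemma}\label{par}
There is $c=c(m,n)>0$ such that
\begin{align*}
&{\rm(a)}\ \ (M^n/R)^{m-1}\ge N^n,&&{\rm(b)}\ \ R\ge Q^{2m/(m-1)},\\
&{\rm(c)}\ \ R\ge N^cQHE^5M/M_0,&&{\rm(d)}\ \ R\ge Q^{1/\kappa}E^6.
\end{align*}
\end{lemma}
\begin{proof}
Since $M^n/R=N^h$, (a) is clear. If $n=1$ and $m\ge9$, then $R\ge Q^{35/8}$, $M/M_0\le Q^{5/8}$, $E\le(Q/H)^{1/3}$ and $1/\kappa\le9/4$. These give (b)--(d).

Let $n\ge2$ and $j\ge12$, so that $HE^5\le Q$. The inequality $R\ge N^cQ^2M/M_0$ amounts to
$$(n+1)j(m-4)-d(m+2n)=(j-6)n^2+nj(j-8)-4j>0,$$
which holds. This gives (c). It also gives (b), since $M/M_0\ge N^{1/(m-1)}$. For (d) it suffices that $R\ge Q^{4/n+6/5}$. If $n\ge5$, this follows from $R\ge Q^2$. If $2\le n\le4$, then $h\le1/2$, and hence $R\ge Q^{7/2}$.
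\end{proof}

\subsection{Frequencies near rank one}\label{rankone}
Let $S(\omega,r)$ have eigenvalue $r$ on the unit vector $\omega$, and $1$ on $\omega^\perp$. In this subsection $M\le M_*\le N$ and $R_*=N/M_*$, and all objects are attached to $(M_*,S)$ with $S=S(\omega,R_*)$. Thus $\delta_S=R_*^{1-m}$.

A lattice has \emph{type} $0$ if $\mathfrak n=1$, and \emph{type} II if it lies in $X_{\rm II}$. Otherwise $\Lambda\cap\mathcal E$ consists of multiples of a primitive vector $w$. We then say that $\Lambda$ has \emph{type} $(Y,\theta)$, where $Y$ and $\theta$ are the powers of $2$ determined by
\begin{equation}\label{type}
|w|_S\asymp YR_*^{-m/d},\qquad|w|\asymp\theta R_*|w|_S.
\end{equation}
Here $R_*^{-1}\ll\theta\ll1$ and $QY\ll R_*$. The vectors satisfying (\ref{type}) fill a volume $\ll Y^d\theta R_*^{1-m}$. If $F(\Lambda)\ne0$, Lemma \ref{osc}(2) gives $Y^d\theta^m\ga1$. Since $d\le2m$, it follows that
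\begin{equation}\label{alive}
Y\ga1,\qquad\theta\ga Y^{-2}.
\end{equation}
We need only consider types satisfying (\ref{alive}), and there are $O(\log^2N)$ of them. For a large constant $C$, put
$$\mathcal T=\{q\in\Z^m\colon|q|\le CQY\theta,\ \operatorname{dist}(q,\R\omega)\le CQY/R_*\}.$$

\begin{lemma}\label{types}
{\rm(1)} The integral of $F\rho$ over type {\rm II} is $\la N^{-s}$.

{\rm(2)} On type $(Y,\theta)$ we have $\rho\ll R_*^{m-1}N^{-s}Y^{-m}\theta^{-1}\,\sharp\mathcal T$. The integral of $F\rho$ over this type is $\la N^{-s}Y^{-j/2}\theta^{-1/2}\,\sharp\mathcal T$.

{\rm(3)} Let $\Lambda_{M_*}(x)p$ have type $(Y,\theta)$, where $p\in\mathcal P$. Then $wp^{-1}=(M_*^{-n/d}q,*)$ with $0\ne q\in\mathcal T$ and $\|qx\|\ll QY/N$. If $\theta R_*$ is large, then $|q|\asymp QY\theta$.
\end{lemma}
\begin{proof}
(1) Argue as in (\ref{holder}), using the second bound of Lemma \ref{tail} with $v\asymp R_*/M_*^n$. By Lemma \ref{par}(a), the integral is
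$$\la\big(R_*^{-n-1}(R_*/M_*^n)^2\big)^{(m-1)/d}=(N^{-n}R_*/M_*^n)^{(m-1)/d}\le N^{-s}.$$

(2) The matrices counted by $\rho$ are $k^\top w$, with $k\in\Z^m$, $|k|\ll R_*/(QY)$ and $|k\cdot\omega|\ll1/(QY\theta)$. So (\ref{dual}) gives the bound on $\rho$. By Lemma \ref{mean}(1), the type has measure $\ll Y^d\theta R_*^{1-m}$. Now apply the Cauchy-Schwarz inequality and Lemma \ref{osc}(1).

(3) The vector $wp^{-1}\in\Lambda_{M_*}(x)$ also satisfies (\ref{type}). We cannot have $q=0$, for then $|wp^{-1}|_S\ge M_*^{m/d}$. The other claims restate (\ref{type}).
\end{proof}

\subsection{Major directions}
Borrowing the language of the circle method, we call a primitive $q_0\in\Z^m$, taken up to sign, \emph{major} if $H:=|q_0|\le QN^{-\eta}$. We attach to it $E=E(H)$, $\omega_0=q_0/H$, and
$$M_1=\Theta^{C_1}E^2M,\qquad R_1=N/M_1,\qquad\Delta=\Theta M_1/(M_0N).$$
The constant $C_1=C_1(m,n)$ is large compared with the exponents implicit in (\ref{alive}). For $r=1,2,3$ define
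\begin{align*}
\mathcal U(r)&=\{\xi\colon N/(2r)\le|\xi|_2\le2rN,\ |\xi-\omega_0^\top\omega_0\xi|_2\le rM_1\},\\
\Sigma(r)&=\{x\colon\|qx\|\le r|q|\Delta\text{ for some }q\in\Z q_0,\ 0<|q|\le\Theta QE\}.
\end{align*}
The sets $\mathcal U(3)$ of distinct major vectors are disjoint. Indeed, the angle between two such vectors is at least $1/(QH)$, where $H$ is the smaller height, while $M_1/N\la E^2/R\le N^{-c}/(QH)$.

Membership of $\Sigma(r)$ depends only on $q_0x$ modulo $\Z^n$. By mollifying, choose $\chi=\chi_{q_0}$ with $1_{\Sigma(1)}\le\chi\le1_{\Sigma(2)}$, whose $k$-th derivative in any direction $y$ is $O_k((|\omega_0y|/\Delta)^k)$. Then
\begin{equation}\label{chislow}
\chi\text{ is slow for }(M_*,S)\text{ whenever }M_*\gg M_0\text{ and }M_*\Omega_S(C_0)\text{ meets }\mathcal U(2).
\end{equation}
To see this, let $\xi$ be a common point. Then $|S^{-1}\xi|\ll M_*$, so $|\omega_0S^{-1}|\ll(M_*+M_1)/N\ll M_*\Delta/\Theta$.

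\subsection{Estimation of the minor part}
\begin{lemma}\label{minor}
Let $N/2\le|\xi|_2\le2N$. If $\xi$ lies in no set $\mathcal U(1)$, then $|\widehat f(\xi)|\la N^{\eta-s}$. If $\xi$ lies in the set $\mathcal U(2)$ of $q_0$, then $|((1-\chi_{q_0})f)^\wedge(\xi)|\la N^{\eta-s}$.
\end{lemma}
\begin{proof}
Let $\chi'=1$ in the first situation and $\chi'=1-\chi_{q_0}$ in the second. By (\ref{chislow}), $\chi'$ is slow for the pairs used below. Let $\sigma_2$ be the second singular value of $\xi$, with $\sigma_2=0$ if $n=1$.

\smallskip
\textsc{Case 1:} $\sigma_2>M$. Use the pair of Subsection \ref{crude}. By (\ref{Mxi}),
$$r_2^{n+1}\cdot r_2\cdots r_n\gg\sigma_2^{n+1}/N\ge N^h.$$
On the left, the exponents of $r_2,\dots,r_t$ add up to $n+t$. We claim that
$$(t-1)(m-t-1-\gamma)\ge\frac{n(n+t)}{(n+1)h}\qquad(2\le t\le n).$$
By concavity it suffices to check the endpoints. For $t=2$ the claim is $n(m-3)-2\ge n(m-4)$. For $t=n$ it is $(n-2)(n+1)(j-2)\ge2n(n-2)$. Both hold. So the last product in (\ref{delta}) is $\gg N^{n/(n+1)}$, and (\ref{holder}) gives $|\widehat{\chi'f}(\xi)|\la N^{-s}$.

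\smallskip
\textsc{Case 2:} $\sigma_2\le M$. Let $\omega$ be a top left singular vector of $\xi$, and let $S=S(\omega,R)$. Then $\xi\in M\Omega_S(C_0)$. By Lemma \ref{slow}, it suffices to bound the integral of $\Phi=\chi'\,|D\circ\Lambda_M|$. By Lemma \ref{transfer}, it suffices to bound $\int F\rho$ over each type taken by $\Lambda_M(x)p$ with $\Phi(x)\ne0$ and $p\in\mathcal P$.

Type $0$ gives $\la R^{-(m-1)/2}\le N^{-s}$, by Lemma \ref{par}(b). Type II gives $\la N^{-s}$. Consider a type $(Y,\theta)$. If $\mathcal T$ does not span a line, then (\ref{blich}) and $R\ge Q^2$ give $\sharp\mathcal T\ll1+Y^2\theta$. By Lemma \ref{types}(2) and (\ref{alive}), the contribution is $\la N^{-s}Y^{2-j/2}\la N^{-s}$.

If $\mathcal T$ spans the line of a primitive vector $q_0$ of length $H$, then $\sharp\mathcal T\ll QY\theta/H$. The contribution is
\begin{equation}\label{line}
\la N^{-s}(Q/H)Y^{1-j/2}.
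\end{equation}
This is $\la N^{\eta-s}$ unless $q_0$ is major and $Y\le E$. In that event $\theta\ga E^{-2}$, so $\theta R$ is large. Lemma \ref{types}(3) gives $q\in\Z q_0$ with
$$0<|q|\ll QE,\qquad\|qx\|\la|q|E^2/N,\qquad\operatorname{dist}(\omega_0,\R\omega)\la E^2/R.$$
By the choice of $C_1$, we have $\xi\in\mathcal U(1)$ and $x\in\Sigma(1)$ for this $q_0$. The first situation is thus excluded. In the second, disjointness shows that $q_0$ is the given major vector, so $\chi'(x)=0$. Hence this type does not occur.
\end{proof}

\subsection{Estimation of the major part}
Fix a major $q_0$, and put $S_1=S(\omega_0,R_1)$. Call a Fourier multiplier \emph{adapted} if its symbol is real and even, and lies in a fixed bounded subset of $C_c^\infty$ as a function of $S_1^{-1}\xi/M_1$. With $Y$ running over powers of $2$, define
$$\mathfrak m_k(x)=\sum_{1\le Y\le\Theta^kE}Y^{-n}\ \sharp\{q\in\Z q_0\colon0<|q|\le QY,\ \|qx\|\le QY/N\}.$$

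\begin{lemma}\label{major}
Let $T$ be adapted, with symbol supported in $\mathcal U(2)$. For some $C=C(m,n)$,
$$\int_\T\big(|T(\chi f)|-\Theta^C\mathfrak m_1\big)_+\la N^{-s}.$$
\end{lemma}
\begin{proof}
Types, $F$, $\rho$ and $\mathcal P$ now refer to $(M_1,S_1)$. For $1\le R'\le R_1$ put $t=R_1/R'$ and $S'=S(\omega_0,R')$. Attach $D'$ and $F'_k$ to $(tM_1,S')$. We have $\mathcal U(2)\subset tM_1\Omega_{S'}(C_0)$. So Lemma \ref{slow}, (\ref{chislow}) and the decay of the kernel of $T$ give, up to a negligible term,
\begin{equation}\label{point}
|T(\chi f)(x)|\ll1_{\Sigma(3)}(x)\,R_1^n\int_{|S_1y|\le\Theta}|D'(\Lambda_{M_1}(x)u_ya_t)|\dd y.
\end{equation}
We apply Lemma \ref{transfer}, choosing $R'$ according to the type of $\Lambda_{M_1}(x)p$.

\smallskip
\textsc{Step 1: Reduction to $Y\le E$.} For $t=1$, the right side of (\ref{point}) is $\la F(\Lambda_{M_1}(x)p)$ for all $p\in\mathcal P$. So we may assume (\ref{alive}). If $x\in\Sigma(3)$, then $\Lambda_{M_1}(x)$ contains a vector $v=(M_1^{-n/d}q,*)$ with $0\ne q\in\Z q_0$ and
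$$M_1^{n/d}|v|_{S_1}\ll|q|(R_1^{-1}+M_1\Delta)\la\frac{QE^5M}{M_0R}\le\frac{N^{-c}}H.$$
Thus type $0$ does not occur. Type II contributes $\la N^{-s}$. For a type $(Y,\theta)$ that occurs, $w$ is proportional to $vp$, and $QY/R_1\la N^{-c}/H$. Integer vectors off $\R q_0$ are at distance at least $1/H$ from this line. Hence $\mathcal T\subset\Z q_0$ and $\sharp\mathcal T\ll QY\theta/H$. If $Y>E$, the contribution is $\la N^{-s}$, as in (\ref{line}).

Fix a type with $Y\le E$. Lemma \ref{types}(3) shows that $Y^{-n}\la\mathfrak m_1(x)$ whenever it occurs. Take $R'=\Theta^{C}Y^2$, with $C$ so large that $R'\ge\max\{1,1/\theta\}$. By Lemma \ref{par}(c), $R'\le R_1$. Also $t\ga R/E^4$. Put
$$\Psi(\Lambda)=\sup_{p\in\mathcal P}R_1^n\int_{|S_1y|\le\Theta}|D'(\Lambda p^{-1}u_ya_t)|\dd y.$$
The relevant vectors $w$ have the form $w_0p_0$, where $p_0\in\mathcal P$ and $w_0\in\R\omega_0\times\R^n$ satisfies (\ref{type}). In Steps 2--4 we prove that, for each such $w$,
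\begin{equation}\label{claim}
\int_{X_w}(\Psi-\Theta^CY^{-n})_+\la\theta^{-1}t^{-\kappa}Y^{-(d-2)/4}.
\end{equation}
Assume this for the moment. Unfold by Lemma \ref{mean}(1), and use the bound for $\rho$ in Lemma \ref{types}(2). The contribution of the type is then
$$\la N^{-s}Y^n\,\sharp\mathcal T\cdot\theta^{-1}t^{-\kappa}Y^{-(d-2)/4}\ll N^{-s}Q\,Y^{n+1-(d-2)/4}\,t^{-\kappa}.$$
The exponent of $Y$ is $(2n+6-j)/4\le2\kappa$. So this is $\la N^{-s}Q(E^6/R)^\kappa\le N^{-s}$ by Lemma \ref{par}(d), as required.

\smallskip
\textsc{Step 2: An average fixing $w_0$.} Let $p=\left(\begin{smallmatrix}A&0\\C&B\end{smallmatrix}\right)\in\mathcal P\mathcal P^{-1}$ and $|S_1y|\le\Theta$. Then $pu_y=u_{y'}p'$, where $y'=Ay(B+Cy)^{-1}$ and $p'\in P\cap B_{S_1}(2)$. The map $y\mapsto y'$ is injective with Jacobian $\asymp1$, and $|S_1y'|\le2\Theta$. Write $y'=v+y''$, with
$$v\in\mathcal V:=\{v\colon\omega_0v=0,\ |v|\le2\Theta\},\qquad|y''|\le2\Theta/R_1.$$
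Since $a_t^{-1}u_{y''}p'a_t\in B_{S'}(\Theta^2)$, we obtain, for $\Lambda\in X_w$,
\begin{equation}\label{avg}
\Psi(\Lambda)\la\frac1{\operatorname{vol}\mathcal V}\int_{\mathcal V}F_2'(\Lambda'u_{tv})\dd v,\qquad\Lambda'=\Lambda p_0^{-1}a_t\in X_{w'},\quad w'=w_0a_t.
\end{equation}
Put $e=(\omega_0,0)$. By (\ref{type}), $w'=\alpha(e+z)$ with $z\in\{0\}\times\R^n$ and
$$|z|\ll1/(\theta R'),\qquad|w'|_{S'}\asymp YR'^{-m/d},\qquad|w'|\asymp\theta R'|w'|_{S'}.$$

\smallskip
\textsc{Step 3: The mean on $X_{w'}$.} Let $\mathcal W$ be the set of vectors $w'+\lambda e+v'$ with $|\lambda|\le c'|w'|$, $v'\perp e$ and $|v'|\le c'|w'|_{S'}$, where $c'$ is a small constant. Such a vector is the image of $w'$ under
$$I+\lambda\,\frac{w'^\top e}{|w'|^2}+\frac{\hat S'^{-2}w'^\top v'}{|w'|_{S'}^2},$$
which is within $2c'$ of $I$ in the norm $\nn\cdot$ of $S'$. We correct its determinant by first dilating a direction orthogonal to $e$ and $w'$. Thus $\mathcal W\subset w'B_{S'}(\Theta)$. Lemmas \ref{mean}(1), \ref{mean}(2) and \ref{osc}(1) give
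$$\operatorname{vol}\mathcal W\int_{X_{w'}}F_3'\ll\int_{\mathcal W}\int_{X_{w''}}F_4'\dd w''\la R'^{-(m-1)/2}\big(\operatorname{vol}\mathcal W+(\operatorname{vol}\mathcal W)^{1/2}\big).$$
By (\ref{alive}), $\operatorname{vol}\mathcal W\asymp Y^d\theta R'^{1-m}\ga Y^{d-2}R'^{1-m}$. Therefore
\begin{equation}\label{meanw}
\int_{X_{w'}}(F_3')^2\ll\int_{X_{w'}}F_3'\la Y^{-(d-2)/2}\la Y^{-n}.
\end{equation}

\smallskip
\textsc{Step 4: The spectral gap.} Let $J\cong\SL_{d-1}(\R)$ be the subgroup fixing $e$ and preserving $e^\perp$. Put $u=I+e^\top z$, so that $w'=\alpha eu$. The group $u^{-1}Ju$ acts on $X_{w'}\cong\mathrm{ASL}_{d-1}(\Z)\backslash\mathrm{ASL}_{d-1}(\R)$, and the action is ergodic by the Mautner phenomenon. The elements $u_{tv}$, $v\in\mathcal V$, lie in $J$ and commute with $u$. The set
$$\mathcal O=\{g\in J\colon|g-I|\le1/2,\ |z(g-I)|\le\theta|z|\}$$
has Haar measure $\gg\theta^{d-1}$. For $g\in\mathcal O$ we have $u^{-1}gu=g-e^\top z(g-I)\in B_{S'}(\Theta)$. So the average in (\ref{avg}) is at most
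$$\int_JF_3'(\Lambda'u^{-1}gu)\dd\vartheta(g),$$
where $\vartheta$ is the law of $u_{tv}g$ for independent uniform $v\in\mathcal V$ and $g\in\mathcal O$.

Let $a\in J$ be the positive block scalar element with $a^{-1}u_va=u_{2\Theta tv}$ whenever $\omega_0v=0$. Then $a\vartheta$ is the law of $u_vag$ with $|v|\le1$. The map $p\mapsto a^{-1}pa$ does not expand $P\cap J$. So, after enlarging $\mathcal O$ to a fixed ball, we may also insert an average over a ball of $P\cap J$ between $u_v$ and $a$. It follows that
$$a\vartheta\le O(\theta^{1-d})\ \vartheta_0*\delta_a*\vartheta_0$$
for a fixed compactly supported measure $\vartheta_0$ with bi-$\mathrm{SO}(d-1)$-invariant density. The last convolution has norm $\ll\Xi(a)$ in the regular representation, where $\Xi$ is the Harish-Chandra function. The standard bound for $\Xi$ gives $\Xi(a)\la t^{-n(m-1)/2}$.

By Lemma \ref{nevo}, $\vartheta$ acts on the functions of mean zero in $L^2(X_{w'})$ with norm $\la\theta^{-1}t^{-\kappa}$. Together with (\ref{meanw}), this proves (\ref{claim}).
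\end{proof}

\subsection{Conclusion}
By convexity, Lemmas \ref{minor} and \ref{major} also hold for the average $f_N$. Let $N$ run over the powers of $2$. Let $\sum_N\varphi_N=1$ be a smooth radial dyadic partition of unity, with $\varphi_N$ supported in $N/2\le|\xi|_2\le2N$.

For each major $q_0$, let $T$ be the adapted multiplier whose symbol is $\varphi_N$ times a cutoff equal to $1$ on $\mathcal U(1)$ and supported in $\mathcal U(2)$. Let $T'$ be adapted, with symbol equal to $1$ on $\mathcal U(2)$ and supported in $\mathcal U(3)$. By Lemma \ref{major},
$$T(\chi_{q_0}f_N)=g_{q_0}+g'_{q_0},\qquad|g_{q_0}|\le\Theta^C\mathfrak m_1,\qquad\int|g'_{q_0}|\la N^{-s},$$
with real summands. The kernel of $T'$ has negligible mass outside $|\omega_0y|\le\Theta/N$. Hence $|T'g_{q_0}|\la\mathfrak m_3$, up to a negligible term.

Fix a Schwartz function $\varphi\ge0$ on $\R^n$, with $\varphi\ge1$ on the unit ball and $\widehat\varphi$ compactly supported. The sum of the functions $\mathfrak m_3$ is at most
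$$\mathfrak M(x)=\sum_{q_0}\ \sum_{1\le Y\le\Theta^3E}Y^{-n}\sum_{\substack{q\in\Z q_0\\0<|q|\le QY}}\ \sum_{k\in\Z^n}\varphi\Big(\frac{N(qx+k)}{QY}\Big).$$
Each pair $(Y,q)$ contributes Fourier coefficients $O(N^{-s})$, only at frequencies $q^\top k$ of size $O(N)$. By the divisor bound, $|\widehat{\mathfrak M}(\xi)|\la N^{-s}$ for $\xi\ne0$. Since $E\le Q/H$, we also have
$$\int\mathfrak M\la Q^{-m}\sum_{q_0}(Q/|q_0|)^2\ll N^{-\eta}.$$

For a suitable $C=C(m,n)$ and large $N$, the function
$$\mathfrak c_N=2^\ell\Big(\Theta^C\mathfrak M+N^{-1}-\sum_{q_0}T'g_{q_0}\Big)$$
is therefore a nonnegative trigonometric polynomial of degree $O(N)$, with $\int\mathfrak c_N\la N^{-\eta}$. We have $T'g_{q_0}=T(\chi_{q_0}f_N)-T'g'_{q_0}$, and the sets $\mathcal U(3)$ are disjoint. So (\ref{approx}) and Lemma \ref{minor} give
$$|\varphi_N(\xi)\widehat\nu(\xi)+\widehat{\mathfrak c_N}(\xi)|\la N^{\eta-s}\qquad(\xi\ne0).$$
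The left side vanishes unless $|\xi|\ll N$.

Sum over all large $N$. For small $\varepsilon$, the function $\mathfrak c=\sum_N\mathfrak c_N$ is integrable and lower semicontinuous, and $\nu+\mathfrak c\dd x$ has Fourier coefficients $O(|\xi|^{2\eta-s})$. Lemma \ref{remove} gives $\dim_{\rm F}\Bad\ge2s-4\eta$. Letting $\eta\to0$ completes the proof of Theorem \ref{main}. \qed

\end{document}
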